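\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\cb}{\textnormal{cb}}
\newcommand{\Alt}{\textnormal{Alt}}

\begin{document}

\title[Simple quotients of hyperbolic groups]{On the finitely presented simple quotients of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-elementary hyperbolic group with no nontrivial finite normal subgroup is a limit, in the space of marked groups, of finitely presented infinite simple groups. It follows that every torsion-free hyperbolic group is a limit of isolated groups, and that every non-elementary hyperbolic group has a finitely presented infinite simple quotient with Kazhdan's Property~(T).
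\end{abstract}
\maketitle

\section{Introduction}

The normal subgroups of a group $G$ form a compact space $\mathcal N(G)$, in which the trivial subgroup has a basis of neighbourhoods $\{N:N\cap F=\emptyset\}$, indexed by the finite subsets $F$ of $G-\{1\}$. When $G$ is free of rank $d$, this is the space $\mathcal G_d$ of marked groups. When $G$ is $d$-generated and finitely presented, $\mathcal N(G)$ is clopen in $\mathcal G_d$ \cite{CGP}. Removing isolated points transfinitely often splits $\mathcal G_d$ into a countable scattered part and a perfect kernel. As in \cite{Cor}, the Cantor-Bendixson rank $\cb(G)$ is the step at which $\{1\}$ is removed from $\mathcal N(G)$, or the symbol $\mathfrak C$ if it never is.

Cornulier \cite{Cor} found finitely presented virtually metabelian groups of every rank less than $\omega^\omega$. He also pointed out that, by a theorem of Olshanskii \cite{Ols}, all non-elementary hyperbolic groups lie in the perfect kernel. We are concerned with how the two parts meet. The scattered part has the same closure as the set of isolated groups. Cornulier, Guyot and Pitsch \cite{CGP} showed that this closure is not the whole space, and asked whether it contains every hyperbolic group.

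The answer is obviously positive for residually finite groups. For an arbitrary hyperbolic group, the standard source of quotients is small cancellation theory. But this produces either further hyperbolic groups or, in the limit, infinitely presented groups, whereas isolated groups are finitely presented. Our main result provides quotients of a different kind.

\begin{thm}\label{main}
Let $H$ be a non-elementary hyperbolic group with no nontrivial finite normal subgroup, and let $F$ be a finite subset of $H-\{1\}$. Then $H$ has a finitely presented, infinite, simple quotient in which no element of $F$ is trivial.
\end{thm}

The assumption on finite normal subgroups is necessary, since they die in every infinite simple quotient.

\begin{cor}\label{coriso}
Every hyperbolic group with no nontrivial finite normal subgroup, and in particular every torsion-free hyperbolic group, is a limit of isolated groups. Moreover, if $H$ is as in Theorem \ref{main} and $P$ is a finitely presented quotient of $H$, then $H$ is a limit of finitely presented quotients $Q$ with $\cb(Q)=\cb(P)$.
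\end{cor}

So the groups in Theorem \ref{main} lie on the boundary of the perfect kernel. If such a group maps onto a non-abelian free group, then by \cite{Cor} each of its neighbourhoods contains groups of every rank less than $\omega^\omega$.

\begin{cor}\label{corT}
Any finitely many non-elementary hyperbolic groups have a common quotient which is finitely presented, infinite, simple, and has Property~\textnormal{(T)}. It can be chosen to be the derived subgroup of the topological full group of a minimal action on the Cantor set.
\end{cor}

Infinite simple quotients of hyperbolic groups were constructed by Olshanskii \cite{Ols}, as infinitely presented direct limits. Finitely presented infinite simple groups with Property~(T) were found among Kac-Moody groups by Caprace and R\'emy \cite{CR}. Belk, Bleak, Matucci and Zaremsky \cite{BBMZ} proved that hyperbolic groups \emph{embed} in finitely presented simple groups, and the recent preprint \cite{OAI} extends this to all finitely generated groups with solvable word problem. These embeddings give no information on quotients. As far as we know, it was open whether every non-elementary hyperbolic group has even one nontrivial finitely presented simple quotient.

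The idea is to apply small cancellation to a Schreier graph of $H$ instead of a Cayley graph. We choose finitely many long words $w_j$, and build a coloured Schreier graph in which the path labelled $w_j$ from a vertex returns \emph{near} this vertex, at a position prescribed by the colours. So $w_j$ acts as a prescribed local permutation, and this forces $H$ to map onto the derived subgroup of a topological full group. The graph is hyperbolic, and is grown by a deterministic local rule. This makes the full group finitely presented, by a criterion from \cite{BBMZ}.

Several ingredients are borrowed. The induction in Section \ref{secsc} is a variant of the windmill argument of Dahmani, Guirardel and Osin \cite{DGO}, and Hull and Osin \cite{HO} used small cancellation to construct highly transitive actions. Section \ref{secft} is modelled on Cannon's cone types and on the subshifts of \cite{CP,CGR}, and uses the colour reduction technique of distributed computing (see \cite{Lin}). The arguments on generation and simplicity follow Matui \cite{Mat} and Nekrashevych \cite{Nek}.

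We do not settle the question of \cite{CGP} in the presence of a finite normal subgroup.

\begin{que}
Is every central extension of a hyperbolic group by a finite group a limit of isolated groups?
\end{que}

\begin{que}
Can the quotient in Theorem \ref{main} be chosen torsion-free when $H$ is? Ours contain all finite groups.
\end{que}

\setcounter{tocdepth}{1}
\tableofcontents

\noindent\textbf{Outline.} Section \ref{seccons} describes the quotients and reduces the results above to three propositions. The first is proved in Sections \ref{secsc} and \ref{secft}, the second in Section \ref{secfp}, and the third in Section \ref{secim}. The last two sections depend only on Section \ref{seccons}.

\section{The simple quotients}\label{seccons}

\subsection{Construction}
Let $H$ and $F$ be as in Theorem \ref{main}. Fix a finite symmetric generating set $\Sigma\subset H-\{1\}$, and let $B_t$ be the ball of radius $t$ in $H$. Choose $r\ge10$ with $F\subset B_r$, and set $B=B_r$. We let $H$ act on sets on the right.

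The set of \emph{colours} is
$$\mathcal C=\Sigma\times\{1,\dots,|B_{10r}|+1\}.$$
The two coordinates of a colour are its \emph{arrow} and its \emph{number}. A colouring of a subset of an $H$-set is \emph{proper} if $z$ and $zg$ have different numbers whenever both are coloured and $g\in B_{10r}-\{1\}$. If $z$ is coloured and has arrow $s$, we write $\sigma(z)=zs$.

Set $J=\mathcal C\times\Alt(B)\times\Sigma$. For $j=(\gamma,\pi,s)\in J$, a proper colouring defines a permutation $y_j$ of the $H$-set, by
$$y_j(zg)=z\pi(g)\qquad\text{for $z$ of colour $\gamma$ and $g\in B$,}$$
all other points being fixed. It moves points by at most $2r$. The coordinate $s$ will only serve to make the quotient perfect.

The group $H$ acts on $\mathcal C^H$ by $(\xi h)(g)=\xi(hg)$, and we colour this $H$-set by $\xi\mapsto\xi(1)$.

\begin{prop}\label{propX}
There are elements $w_j\in s[H,H]$, for $j=(\gamma,\pi,s)\in J$, and a minimal closed invariant subset $X\subset\mathcal C^H$, properly coloured, with the following properties.
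\begin{enumerate}
\item\label{X1} Each $w_j$ acts on $X$ as $y_j$.
\item\label{X2} The set $X$ is infinite, hence is a Cantor set.
\item\label{X3} There is $R$ such that, if $\xi,\xi'\in X$ and $\sigma^i(\xi)$, $\sigma^i(\xi')$ agree on $B_R$ for all $i\ge0$, then $\xi=\xi'$.
\item\label{X4} For every $t$ there is $T$ with the following property. For every $h\in H$ there is $T_h$ such that, for $i\ge T_h$ and $\xi\in X$, one can write
$$\sigma^{i'}(\xi h)=\sigma^i(\xi)g,\qquad i'\ge0,\quad g\in B_T.$$
This can be done so that $i'$, $g$, and the restrictions to $B_t$ of $\sigma^k(\xi h)$ for $k\le i'$, depend only on $h$, $i$, the restriction of $\xi$ to $B_{T_h}$, and the restrictions to $B_T$ of $\sigma^k(\xi)$ for $k\le i$.
\end{enumerate}
\end{prop}

An \emph{$H$-map} is a homeomorphism between clopen subsets of $X$ which locally agrees with elements of $H$. For $U$ clopen, let $G_U$ be the group of $H$-maps from $U$ onto itself, extended by the identity outside $U$. So $G=G_X$ is the topological full group. Three $H$-maps $\theta_1,\theta_2,\theta_3$ with a common domain and disjoint ranges define a \emph{$3$-cycle} in $G$, which permutes $\theta_1(\xi),\theta_2(\xi),\theta_3(\xi)$ cyclically for each $\xi$ and fixes all other points.

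\begin{prop}\label{propG}
The derived subgroup $G'$ is generated by the $3$-cycles. It is simple and finitely presented.
\end{prop}

\begin{prop}\label{propE}
The image $E$ of $H$ in $G$ contains all $3$-cycles.
\end{prop}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{propG} and \ref{propE}, $G'\subset E\subset G$. If $j=(\gamma,1,s)$, then $w_j$ acts trivially and belongs to $s[H,H]$. So $E$ is perfect, and $E=G'$. This group is simple and finitely presented, and it is infinite because it acts minimally on an infinite set. Since the colouring is proper, the elements of $F$ have no fixed point in $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coriso}]
Finite groups and finitely presented simple groups are isolated, and elementary hyperbolic groups are residually finite. This gives the first statement.

For the second, fix $F$ and let $E$ be given by the theorem. The kernel of $H\to P$ maps onto a normal subgroup of $E$. If this subgroup is trivial, then $F$ survives in $P$, and we take $Q=P$. Otherwise $H$ maps onto $Q=E\times P$. The normal subgroups of $Q$ that miss a given nontrivial element of $E$ are exactly those of $P$, so $\cb(Q)=\cb(P)$.
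\end{proof}

\begin{proof}[Proof of Corollary \ref{corT}]
Add to the family a cocompact lattice in $\textnormal{Sp}(2,1)$, which is hyperbolic and has Property~(T). By \cite{Ols}, these groups have a common non-elementary hyperbolic quotient. Mod out its largest finite normal subgroup, and apply the construction above.
\end{proof}

\section{Schreier graphs with prescribed permutations}\label{secsc}

\subsection{Strands and chains}
We view $H$ as the vertex set of its Cayley graph, which is $\delta$-hyperbolic with $\delta\ge1$. The $t$-neighbourhood of a subset $Y$ is denoted by $Y^{+t}$. Given elements $w_j$, we fix geodesics $[1,w_j]$, and call $S(x,j)=x[1,w_j]$ a \emph{strand} of index $j$. Strands with different pairs $(x,j)$ are regarded as different. In the next lemma we add two spare indices to $J$; they are not used again until Lemma \ref{limit}(\ref{Z5}).

\begin{lem}\label{words}
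There are $\lambda\ge\delta+10r$ and $L$, with $L/\lambda$ as large as we wish, and elements $w_j$ of length at least $L$, such that $w_j\in s[H,H]$ for $j=(\gamma,\pi,s)$, and $S\cap S'^{+2\delta}$ has diameter at most $\lambda$ for any two different strands $S,S'$.
\end{lem}
\begin{proof}
Since $H$ has no nontrivial finite normal subgroup, it contains a hyperbolically embedded free subgroup $\Phi=\langle a,b\rangle$ of rank two \cite[Theorem 6.14]{DGO}. So $\Phi$ is quasiconvex and malnormal. Identify the indices with positive integers, and for $N$ large set
$$u_j=\prod_{i=jN+1}^{jN+N}a^iba^{-i}b^{-1},\qquad w_j=su_j,$$
with $s=1$ for the spare indices. Each subword $b^{\pm1}a^ib^{\mp1}$ occurs at most once in the words $u_j^{\pm1}$ taken together. So in the Cayley tree of $\Phi$, two different translates of the paths $[1,u_j]$ overlap along a length at most linear in $N$.

The strand $S(x,j)$ is at bounded Hausdorff distance from the image of such a path in the coset $xs\Phi$. Neighbourhoods of different cosets have uniformly bounded intersection, and $\Phi$ is undistorted. Hence $\lambda$ can be taken linear in $N$, while $|w_j|$ grows at least quadratically.
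\end{proof}

In this section $O(t)$ denotes a quantity bounded by an absolute constant times $t$. We fix the $w_j$ and an integer $\tau$ so that $\tau/\lambda$ and $L/\tau$ are large compared with all absolute constants below. Two paths \emph{follow} each other along two arcs if these arcs are at Hausdorff distance $O(\lambda)$. By Lemma \ref{words}, different strands follow each other along a length $O(\lambda)$ only. We use the following standard consequences of thinness of triangles.

\begin{itemize}
\item[(H1)] If $Y$ is $t$-quasiconvex, then $Y^{+t}$ is $3\lambda$-quasiconvex.
\item[(H2)] Let $Y$ be $3\lambda$-quasiconvex, and let $q\in Y$ be nearest to a point $p\notin Y^{+t}$. A geodesic from $p$ to a point of $Y^{+t}$ follows $[p,q]$ until it is at distance $t+O(\lambda)$ from $q$. A geodesic with both ends in $Y^{+t}$ stays in $Y^{+t+O(\lambda)}$; apart from initial and final segments of length $t+O(\lambda)$, it stays in $Y^{+O(\lambda)}$.
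\item[(H3)] Consider a broken geodesic whose Gromov products at the corners are $O(\lambda)$, and whose segments, except perhaps the first and the last, have length at least $L/10$. Then it follows the geodesic between its endpoints.
\end{itemize}

For $x\in H$, $j\in J$ and $v\in B_{2r}$, set $k=xw_jv^{-1}x^{-1}$. The strands $k^mS(x,j)$, $m\in\mathbf Z$, form a \emph{chain} $A$ of index $j$, once we join consecutive strands by translates of a fixed geodesic $[1,v]$, called \emph{junctions}. We write $k_A=k$. The strand preceding $S(x,j)$ in $A$ ends at $xv$, and $A$ is determined by two consecutive strands. Its stabilizer in $H$ is $\langle k_A\rangle$.

By (H3), arcs of chains follow geodesics, so that (H2) applies to them, and $k_A$ translates $A$ by $|w_j|+O(\lambda)$. A strand which is not part of $A$ follows $A$ along a length $O(\lambda)$ only.

\subsection{The inductive step}

\begin{defn}
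A \emph{stage} consists of a subgroup $K$ of $H$, a subset $Y\ni1$, and a colouring of $W=Y^{+10\tau}$, such that:
\begin{itemize}
\item[(S1)] $Y$ is $K$-invariant and $3\lambda$-quasiconvex, and $K\backslash Y$ is finite;
\item[(S2)] the colouring is $K$-invariant and proper, so that it defines permutations $y_j$ of $H$ commuting with left multiplication by $K$;
\item[(S3)] each strand $S=S(x,j)$ with $j\in J$ is either \emph{attached}, meaning that $S\subset Y$ and $Kxw_j=Ky_j(x)$, or \emph{free}, meaning that $S\cap Y^{+\tau}$ has diameter at most $30\tau$;
\item[(S4)] for each $k\in K-\{1\}$ there is a chain $A$, of some index $j$, such that $k_A\in K$, the translation length of $k$ is at least $0.9|w_j|$, and the axis of $k$ follows $A$ along a length at least $0.9|w_j|$.
\end{itemize}
\end{defn}

We start with $K_0=\{1\}$, $Y_0=\{1\}$, and any proper colouring of $W_0$.

Fix a stage and a free strand $S=S(x,j)$. By (H2), at most one endpoint of $S$ lies in $Y^{+20\tau}$. Define a chain $A(S)$ of index $j$ containing $S$ as follows.
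\begin{itemize}
\item If $x\in Y^{+20\tau}$, the strand preceding $S$ ends at $y_j(x)$.
\item If $xw_j\in Y^{+20\tau}$, the strand succeeding $S$ starts at $y_j^{-1}(xw_j)$.
\item Otherwise, $A(S)$ is the chain with $v=1$.
\end{itemize}
Let $\mathcal A$ be the set of chains $A(S)$, where $S$ ranges over the free strands meeting $Y^{+\tau}$. It is $K$-invariant, with finitely many orbits.

\begin{lem}\label{chains}
Let $A\in\mathcal A$.
\begin{enumerate}
\item\label{ch1} Every strand $S'$ of $A$ that meets $Y^{+5\tau}$ is free and satisfies $A(S')=A$. The set $A\cap Y^{+20\tau}$ has diameter $O(\tau)$.
\item\label{ch2} Let $p\in A-Y^{+5\tau}$, and let $p'$ lie in $Y$ or in a chain $A'\in\mathcal A-\{A\}$. Then $[p,p']$ follows $A$ from $p$ until it enters $Y^{+4\tau}$.
\end{enumerate}
\end{lem}
\begin{proof}
(\ref{ch1}) Write $A=A(S)$, where $S$ meets $Y^{+\tau}$, and suppose $S'\ne S$. By (H2), an arc of $A$ from $S$ to $S'$ stays in $Y^{+6\tau}$. It contains an endpoint of $S$, which must be the one used to define $A$. Let $S''$ be the strand across the junction at this endpoint.

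Write $S$ and $S''$, in their order along $A$, as $S(x^-,j)$ and $S(x^+,j)$, so that $x^-w_j=y_j(x^+)$. If the first is attached, then $Ky_j(x^-)=Ky_j(x^+)$. If the second is attached, then $Kx^+w_j=Kx^-w_j$. In both cases $Kx^-=Kx^+$, so both strands are attached. As $S$ is free, we conclude that $S''$ is free. Then $A(S'')=A$ by definition. The other endpoint of $S''$ is outside $Y^{+20\tau}$, so $S'=S''$.

Thus at most two strands of $A$ meet $Y^{+5\tau}$, and they are free. The bound on the diameter now follows from (H2).

(\ref{ch2}) For $p'\in Y$ this is (H2). Otherwise choose $a'\in A'\cap Y^{+\tau}$. By (H2), $[p,a']$ follows $A$ until it is at distance $\tau+O(\lambda)$ from $Y$. In the triangle $(p,p',a')$, this side first follows $[p,p']$, and then follows $[p',a']$, hence $A'$. Suppose that the change occurs outside $Y^{+3\tau}$. Then $A$ and $A'$ follow each other along a length $\tau$ within $Y^{+4\tau}$. So they share a strand meeting $Y^{+5\tau}$, and $A=A'$ by (\ref{ch1}), a contradiction.
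\end{proof}

By Lemma \ref{chains}(\ref{ch1}), $K$ acts freely on $\mathcal A$. Let $K'$ be the free product of $K$ and the groups $\langle k_A\rangle$, where $A$ ranges over representatives of the orbits; it comes with a homomorphism to $H$. To the vertices $gK$ and $g\langle k_A\rangle$ of its Bass-Serre tree we associate the sets $gW$ and $gA$. So the neighbours of $W$ are the chains of $\mathcal A$, and the neighbours of $A$ are the sets $k_A^mW$.

\begin{lem}\label{tree}
Let $x,x'$ lie in the sets associated with two vertices of the tree. For each chain strictly between these vertices, of index $j$ say, $[x,x']$ follows this chain along a length at least $|w_j|-O(\tau)$. These arcs, called bridges, are met in order. Moreover $[x,x']$ lies in the $O(\lambda)$-neighbourhood of the union of the sets on the segment of the tree between the two vertices.
\end{lem}
\begin{proof}
Let $A_1,\dots,A_n$ be the chains in question. The two neighbours of $A_i$ on the segment differ by a non-zero power of $k_{A_i}$. By Lemma \ref{chains}(\ref{ch1}) they meet $A_i$ in two sets of diameter $O(\tau)$, separated by an arc of length at least $|w_j|-O(\tau)$. Let $m_i$ be the midpoint of this arc, and set $m_0=x$, $m_{n+1}=x'$.

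By Lemma \ref{chains}(\ref{ch2}) and (H2), the geodesics $[m_i,m_{i-1}]$ and $[m_i,m_{i+1}]$ follow the two halves of the arc, except for a length $O(\tau)$ at their far ends. So (H3) applies to the broken geodesic $m_0,\dots,m_{n+1}$. Finally, by thinness of quadrilaterals and (H1), each $[m_i,m_{i+1}]$ lies in the $O(\lambda)$-neighbourhood of the union of one translate of $W$ and at most two adjacent chains.
\end{proof}

In particular, two sets at distance at least $3$ in the tree, or two different translates of $W$, are at distance at least $L/2$ in $H$. So $K'$ embeds in $H$, and the colouring extends to a $K'$-invariant proper colouring of $K'W$. Set
$$Y^*=K'\Big(W\cup\bigcup_{A\in\mathcal A}A\Big),\qquad Y'=(Y^*)^{+\tau},\qquad W'=Y'^{+10\tau}.$$
Declare \emph{attached} the $K'$-translates of the previously attached strands and of the strands of the chains in $\mathcal A$. We colour the $K'$-orbits in $W'-K'W$ one at a time, in any order and with any arrows, subject to one rule:
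\begin{itemize}
\item[$(*)$] the number given to $x$ differs from those already given in $xB_{10r}$, and differs from the number of $\gamma$ whenever an attached strand of index $(\gamma,\pi,s)$ starts in $xB$.
\end{itemize}

\begin{prop}\label{step}
Rule $(*)$ can always be obeyed, and $(K',Y')$ with the resulting colouring is a stage.
\end{prop}
\begin{proof}
By Lemma \ref{tree}, $Y^*$ is $O(\lambda)$-quasiconvex, so (S1) follows from (H1). An element of $K'$ fixing a vertex of the tree is conjugate into $K$ or into some $\langle k_A\rangle$, and (S4) is clear for it. For the other elements, (S4) follows by applying Lemma \ref{tree} to long segments of their axis in the tree. In particular nontrivial elements of $K'$ move every point by at least $L/2$.

\emph{The strands not declared attached are free.} Suppose that such a strand $S$ has two points in $(Y^*)^{+2\tau}$ at distance more than $30\tau$. Then $S$ follows a geodesic between two points of $Y^*$ along a length $26\tau-O(\lambda)$. It follows each chain of $K'\mathcal A$ along a length $O(\lambda)$ only. So by Lemma \ref{tree}, it contains a segment of length $25\tau$ whose ends are $O(\lambda)$-close to a single translate $gW$. By (H2), $g^{-1}S$ meets $Y^{+\tau}$. Hence $g^{-1}S$ was attached or belongs to a chain of $\mathcal A$, a contradiction.

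\emph{The attached strands satisfy $K'xw_j=K'y_j(x)$ for the colouring of $K'W$.} Within $Y^{+30\tau}$, this colouring coincides with the old one. This settles the previously attached strands, and the chains defined by an endpoint in $Y^{+20\tau}$. For any other chain $A\in\mathcal A$ we have $v=1$, and by (H2) all its junctions are outside $Y^{+11\tau}$. They are therefore outside $(k_A^mY)^{+11\tau}$ for all $m$, and the other translates of $W$ are far from $A$. So $y_j$ fixes these junctions, as required.

\emph{At most one attached strand starts in $xB$, for $x\notin K'W$.} The starting point of such a strand is at distance more than $9\tau$ from $K'Y$, so the strand belongs to a chain of $K'\mathcal A$. Two starting points on the same chain are far apart. So are two such points on different chains, by Lemma \ref{chains}(\ref{ch2}) if these chains are at distance $2$ in the tree, and by Lemma \ref{tree} otherwise.

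Thus $(*)$ excludes at most $|B_{10r}|$ numbers, and can be obeyed. Giving $x$ the colour $\gamma$ changes $y_j$ only for $j=(\gamma,\pi,s)$, and only on $K'xB$. By $(*)$, no attached strand of index $j$ starts there. So (S2) and (S3) hold at the end.
\end{proof}

\subsection{The limit}
Iterating, we obtain stages $(K_n,Y_n)$ with coloured sets $W_n$. Let $K_\infty=\bigcup K_n$, and let $Z=K_\infty\backslash H$, viewed as a Schreier graph. Let $D_n=K_n\backslash W_n$, a finite subset of the graph $K_n\backslash H$. Set $L_1=\max_j|w_j|+50\tau$. For $z\in Z$, let $c_z\in\mathcal C^H$ map $g$ to the colour of $zg$; the next lemma shows that this makes sense.

\begin{lem}\label{limit}
\begin{enumerate}
\item\label{Z1} The map $D_n\to Z$ preserves distances, so $Z$ is the increasing union of the $D_n$. Two vertices of $D_n$ at distance $t$ are joined in $D_n$ by a path of length at most $t+40\tau$. Each vertex of $D_{n+1}$ is joined to $D_n$ by a path in $D_{n+1}$ of length at most $L_1$.
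\item\label{Z2} The graph $Z$ is properly coloured, and $zw_j=y_j(z)$ for all $z\in Z$ and $j\in J$.
\item\label{Z3} The graph $Z$ is hyperbolic, with a constant independent of the choices of colours.
\item\label{Z4} For every $t$ there is $t'$ such that the restriction of $c_z$ to $B_{t'}$ determines which elements of $B_t$ fix $z$.
\item\label{Z5} The balls of $Z$ grow exponentially, uniformly in their centre.
\end{enumerate}
\end{lem}
\begin{proof}
(\ref{Z1}) Let $x,x'\in W_n$ and $g\in K_{n+1}-K_n$. The geodesic $[x,gx']$ crosses a bridge, in some chain $A$, and therefore $d(x,k_A^{\pm1}gx')<d(x,gx')$ for a suitable sign. So the distance from $x$ to $K_{n+1}x'$ is attained on $K_nx'$, and the first assertion follows by induction. For the second, move from both points to $Y_n$, and use a geodesic between the two points so obtained; it stays in $W_n$. The third is clear from the definition of $W'$.

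(\ref{Z2}) Every strand eventually meets $Y_n$, and is attached from the next stage on.

(\ref{Z3}), (\ref{Z4}) A nontrivial closed path in $Z$ lifts to a bi-infinite periodic path in $H$, with period $k\in K_\infty$. Suppose first that the lift is not a $100\lambda$-local geodesic; this is the case if $k=1$. Then we can shorten the closed path by a bounded relation of $H$. Otherwise the lift follows the axis of $k$. By (S4), an arc contained in one period, of length at most $2L_1$, joins two points which are $O(\lambda)$-close to points at distance $0.7|w_j|$ on a chain $A$ of index $j$, with $k_A\in K_\infty$. Going round the other side of the image of $A$ in $Z$, we replace this arc by a path of length $0.3|w_j|+O(\lambda)$.

So every closed path can be shortened by a modification of bounded size. This linear isoperimetric inequality implies (\ref{Z3}), by \cite[III.H.2.9]{BH}. It also shows that each element of $B_t$ fixing $z$ is a product of elements $g(w_jv^{-1})^{\pm1}g^{-1}$, where $|g|$ is bounded in terms of $t$, $v\in B_{2r}$, and $zgw_j=zgv$. By (\ref{Z2}), the last condition can be read from the colours on $zgB$. This gives (\ref{Z4}).

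(\ref{Z5}) Consider the two elements $w_j$ with spare indices. By (H3) they generate a free group of rank two, whose nontrivial elements have axes following concatenations of spare strands. Such an axis follows no chain along a length $L/2$. By (S4), this free group acts freely on $Z$.
\end{proof}

\section{A colouring of finite type}\label{secft}

We now specify the choices left open in Section \ref{secsc}, so that the colouring is produced by a local rule. In this section, ``bounded'' means independent of the stage and of the position in $Z$.

\subsection{Rays}
The \emph{level} $\ell(z)$ is the least $n$ such that $z\in D_n$. Levels of adjacent vertices differ by at most one. Order $\Sigma$. The arrow of a vertex of level $n+1$ is the first generator that brings it closer to $D_n$ in the path metric of the subgraph $D_{n+1}$. The \emph{ray} of $z$ is the path $z,\sigma(z),\sigma^2(z),\dots$, stopped when it reaches $D_0$. The level is non-increasing along a ray, and at most $L_1$ of its vertices have any given level.

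An \emph{$M$-ascent} from $z$ is a finite sequence of vertices starting at $z$, with strictly decreasing levels, in which consecutive terms are at distance at most $M$. For instance, the first vertices of each level on a ray form an $L_1$-ascent.

\begin{lem}\label{ft}
For $M\ge L_1$ there is $\Delta(M)$, independent of the choices of colours, with the following property. If $q,q'$ are terms of $M$-ascents from $z,z'$, and
$$|\ell(q)-\ell(q')|\le M,\qquad \ell(q)\le\ell(z)-d(z,z'),$$
then $d(q,q')\le\Delta(M)$.
\end{lem}
\begin{proof}
Extend both ascents to $D_0$. Since $\ell$ is $1$-Lipschitz, they are quasigeodesics. By Lemma \ref{limit}(\ref{Z3}), $q$ is at bounded distance from the second ascent or from a point of $[z,z']$. In the latter case, the inequality on $\ell(q)$ forces this point to be at bounded distance from $z'$. So $q$ is at bounded distance from a term of the second ascent. Comparing levels, this term is boundedly many steps away from $q'$.
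\end{proof}

\subsection{The order of colouring}
Set $R_0=\lceil\Delta(L_1)\rceil+6L_1$. Besides its colour, each vertex will receive a \emph{tag} in $\{1,\dots,|B_{R_0}|\}$, in such a way that different vertices at distance at most $R_0$ have different tags. For levels $n\le R_0$ we choose tags and numbers greedily, in any order.

Let $z$ have level $n>R_0$, and let $p$ be the first vertex of level $n-R_0$ on its ray. The \emph{name} of $z$ consists of the tag of $p$ and the word read from $z$ to $p$. Names belong to a finite set, which we order once and for all.

Suppose that $z,z'$ have level $n$, the same name, and $d(z,z')\le R_0$. Then $d(p,p')\le R_0$ by Lemma \ref{ft}, which applies however the construction is continued. So $p=p'$, and then $z=z'$. We can therefore treat the vertices of level $n$ in rounds, one for each name. In each round, every vertex with the current name receives the least tag not yet used within distance $R_0$, and the least number allowed by $(*)$. Vertices treated in the same round do not interact.

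\subsection{Determinism}
The \emph{label} of a vertex $z$ of level $n$ consists of its colour, its tag, the differences $\ell(zs)-\ell(z)$ for $s\in\Sigma$, and whether $z$ lies in the image of $Y_n$. For $z\in D_n$, the \emph{$(n,t)$-pattern} at $z$ consists of the integer $n-\ell(z)$ and the list of words of length at most $t$ which can be read from $z$ inside $D_n$, together with the labels of their endpoints.

\begin{lem}\label{local}
For every $t$ there is $t'$ such that, for $n\ge R_0$ and $z\in D_n$, the $(n+1,t)$-pattern at $z$ is a function of the $(n,t')$-pattern at $z$. This function does not depend on $n$.
\end{lem}
\begin{proof}
Lift $z$ to $x\in W_n$. As in Lemma \ref{limit}(\ref{Z1}), the $(n,t')$-pattern determines $W_n$, $Y_n$ and the labels on the ball of radius $t'-40\tau$ about $x$. A strand is attached exactly when it is contained in $Y_n$. So the chains of $\mathcal A$ passing through a given ball about $x$ are determined by the pattern on a larger ball.

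By Lemma \ref{tree}, a translate of $W_n$ or of a chain that meets a given ball about $x$ is reached from $W_n$ by boundedly many bridges, each of bounded length. Translating back along these bridges, one at a time, moves the relevant part of it to a part of $W_n$, or of a chain of $\mathcal A$, at bounded distance from $x$. Hence, on any given ball about $x$, a pattern of bounded radius determines $K_{n+1}W_n$ with its labels, the sets $Y_{n+1}$ and $W_{n+1}$, and the attached strands.

The arrow and the name of a new vertex involve only a bounded neighbourhood. Finally, tags and numbers are assigned in boundedly many rounds, each of which consults balls of bounded radius.
\end{proof}

A word $u$ is \emph{descending} at $p$ if the ray of $pu$ begins by reading $u^{-1}$.

\begin{lem}\label{determ}
There is $R_1$ with the following property. Suppose that $p,p'$ have level greater than $R_0$, and that $pg$ and $p'g$ have the same label for all $g\in B_{R_1}$. Then the same words are descending at $p$ and at $p'$. If $u$ is such a word and $|u|\ge L_1(2|g|+2)$, then $pug$ and $p'ug$ have the same colour.
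\end{lem}
\begin{proof}
Let $M_1$ be the number $t'$ given by Lemma \ref{local} for $t=6L_1$, and set $M=M_1+5L_1$ and $n_0=\ell(p)$. Say that a path from $p$ is \emph{matched} if the path from $p'$ reading the same word carries the same labels. Let $u$ be descending at $p$, with $|u|\ge L_1(2|g|+2)$, and let $\gamma_0$ be the path from $p$ reading $u$ and then a shortest word for $g$. It is enough to show that $\gamma_0$ is matched: the descending words of length less than $2L_1$ are dealt with by taking $R_1\ge2L_1$, and $p,p'$ play symmetric roles.

Let $\Omega$ be the set of terms of those $M$-ascents which start on $\gamma_0$ and whose terms, except perhaps the last, have level greater than $n_0$. We prove by induction on $n\ge n_0$ that every path from $p$ in $\Omega\cap D_n$ is matched.

We have $\ell(pu)\ge n_0+2|g|+1$. So Lemma \ref{ft}, applied to these ascents and to the ray of $pu$, shows that $\Omega\cap D_{n_0}$ lies in the ball of radius $\Delta(M)+L_1$ about $p$. This radius is independent of $u$ and $g$. If $R_1$ is large enough, Lemma \ref{limit}(\ref{Z4}) shows that this ball is isomorphic, with its labels, to the ball about $p'$. This settles the case $n=n_0$.

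Now let $\gamma=(q_0,q_1,\dots)$ be a path from $p$ in $\Omega\cap D_{n+1}$. Let $\hat q_i$ be the first vertex of $D_n$ on the ray of $q_i$. If $q_i$ and $q_{i+1}$ both lie in $D_n$, join $\hat q_i$ to $\hat q_{i+1}$ by the edge of $\gamma$. Otherwise call $i$ \emph{new}, and join them by a path in $D_n$ of length at most $3L_1$, using Lemma \ref{limit}(\ref{Z1}). We obtain a path $\hat\gamma$ from $p$ in $D_n$.

If $i$ is new, then $\Omega$ contains all vertices of $D_n$ within distance $M$ of a vertex of level $n+1$ among $q_i,q_{i+1}$. So $\hat\gamma$ lies in $\Omega$, and so do its extensions inside $D_n$ by words of length at most $M_1$ at such $\hat q_i$. By induction all these paths are matched. Hence the $(n,M_1)$-pattern at $\hat q_i$ equals the $(n',M_1)$-pattern at the corresponding vertex $\hat q_i'$ on the side of $p'$, where $n'=n+\ell(p')-\ell(p)$. By Lemma \ref{local}, the $(n+1,6L_1)$-pattern at $\hat q_i$ equals the $(n'+1,6L_1)$-pattern at $\hat q_i'$.

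The closed path through $\hat q_i,q_i,q_{i+1},\hat q_{i+1}$ lies in $D_{n+1}$ and has length at most $6L_1$. Its copy at $\hat q_i'$ therefore carries the same labels. This copy is closed, because its two ends have the same tag and $6L_1\le R_0$. By induction on $i$, the copy of $\gamma$ at $p'$ passes through the copies of the $q_i$ in these closed paths. So $\gamma$ is matched.
\end{proof}

\subsection{Proof of Proposition \ref{propX}}
The limits of the $c_z$, as $\ell(z)\to\infty$, form a non-empty closed invariant subset of $\mathcal C^H$. Let $X$ be a minimal closed invariant subset of it. By Lemma \ref{limit}(\ref{Z2}), $X$ is properly coloured and satisfies (\ref{X1}).

(\ref{X2}) Suppose that $X$ is finite. Given $t$, choose $z$ of large level such that $c_z$ agrees with some $\xi\in X$ on a very large ball. Let $p$ be a vertex of level $\ell(z)-t$ on the ray of $z$. By Lemma \ref{ft}, the ray of any vertex $zg$ with $g\in B_t$ comes within bounded distance of $p$ after at most $L_1(2t+1)$ steps. The word it reads is determined by the number of steps and by $\xi g\in X$. So the ball of radius $t$ about $z$ has a number of vertices at most linear in $t$. This contradicts Lemma \ref{limit}(\ref{Z5}).

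(\ref{X3}) Descending words can be read from the arrows, so they make sense for any $\xi\in\mathcal C^H$. Call \emph{horn} of $\xi$ the set of its descending words $u$, together with the colours $\xi(ug)$ for $|u|\ge L_1(2|g|+2)$. By Lemma \ref{determ}, the $c_p$ with $\ell(p)>R_0$ have only finitely many horns. Each $\xi\in X$, being a limit of such $c_p$, has one of these horns. Any two of them differ within some ball. So there is $R$ such that the horn of $\xi\in X$ is determined by the restriction of $\xi$ to $B_R$.

Suppose that $\sigma^i(\xi)$ and $\sigma^i(\xi')$ agree on $B_R$ for all $i$. Then they have the same horn, and the same descending word of length $i$ leads from them back to $\xi$ and $\xi'$. Taking $i\ge L_1(2|g|+2)$, we get $\xi(g)=\xi'(g)$.

(\ref{X4}) Let $z$ have very large level. Set $\Delta_1=\Delta(L_1)+L_1$ and $i_0=L_1(|h|+1)$. By Lemma \ref{ft}, for $i\ge i_0$ the vertex $\sigma^i(z)$ is within $\Delta_1$ of a vertex $q_i=\sigma^{i'}(zh)$ of the ray of $zh$. We select $q_i$, and $g\in B_{\Delta_1}$ with $q_i=\sigma^i(z)g$, recursively, always taking the first possibility.

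The choice of $q_{i_0}$ takes place in a ball about $z$ whose radius depends only on $h$. Given $q_i$, any candidate for $q_{i+1}$ is within $2\Delta_1+1$ of $q_i$. Comparing levels, it is at most $L_1(2\Delta_1+2)$ steps away from $q_i$ along the ray of $zh$. These vertices, and their $t$-neighbourhoods, lie in a ball about $\sigma^i(z)$ whose radius does not depend on $h$. By Lemma \ref{limit}(\ref{Z4}), this ball is determined, as a coloured graph, by the restriction of $c_{\sigma^i(z)}$ to some $B_T$, with $T$ independent of $h$. This gives the required dependence for $c_z$. For fixed $h$ and $i$ only finitely many colours are involved, so the statement passes to limits. \qed

\section{Finite presentation of the derived subgroup}\label{secfp}

\subsection{Compression}
The map $\sigma$ agrees locally with elements of $\Sigma$, so it is an open map of $X$. By Proposition \ref{propX}(\ref{X3}), it is conjugate to a one-sided subshift. An open one-sided subshift is of finite type \cite{Par}. We can therefore identify $(X,\sigma)$ with the shift on the infinite paths of a finite directed graph without sinks, in such a way that the first edge of a path determines its arrow.

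Let $\Gamma$ be a strongly connected component of this graph which no edge leaves, and let $C\subset X$ be the clopen set of infinite paths in $\Gamma$. Since $X$ has no isolated point, $\Gamma$ is not a cycle. For a finite path $\alpha$ in $\Gamma$, the \emph{cone} $C_\alpha$ is the set of infinite paths $\alpha\omega$ that begin with $\alpha$. If $\alpha$ and $\beta$ end at the same vertex, then $\alpha\omega\mapsto\beta\omega$ is an $H$-map.

\begin{lem}\label{compress}
Let $U,V$ be non-empty clopen subsets of $X$.
\begin{enumerate}
\item\label{c1} Some $H$-map sends $U$ onto a proper subset of $V$.
\item\label{c2} Every $H$-map between proper clopen subsets of $U$ extends to a product of $3$-cycles in $G_U$.
\end{enumerate}
\end{lem}
\begin{proof}
(\ref{c1}) By minimality, $U$ is a finite disjoint union of $H$-translates of cones, and $V$ contains a translate of a cone. Any cone contains arbitrarily many disjoint cones ending at prescribed vertices.

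(\ref{c2}) Let $V_0$ be the domain and $V_3$ the range. If they are disjoint and do not cover $U$, then (\ref{c1}) provides a third copy of $V_0$, and a single $3$-cycle suffices. In general, choose disjoint non-empty clopen sets $O\subset U-V_0$ and $O'\subset U-V_3$. Factor the map through copies $V_1\subsetneq O$ and $V_2\subsetneq O'$ of $V_0$, and apply the first case three times.
\end{proof}

\begin{lem}\label{simple}
The group $G'$ is generated by the $3$-cycles and is simple. For every non-empty clopen set $U$, we have $G=G'G_U$.
\end{lem}
\begin{proof}
The $3$-cycles generate a normal subgroup $G^+$ of $G$, contained in $G'$. Any $f\in G$ agrees with an element of $G^+$ on a small clopen set $V$, by Lemma \ref{compress}(\ref{c2}). So $f\in G^+G_{X-V}$. By the same lemma, $G_{X-V}$ is conjugate into $G_U$ by an element of $G^+$. Hence $G=G^+G_U$. Applying this to two disjoint sets $U$, we see that $G/G^+$ is abelian. So $G^+=G'$.

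Let $N$ be a normal subgroup of $G'$ with a nontrivial element $f$, and choose $U$ disjoint from its image under $f$. For $g,g'\in G'\cap G_U$, the double commutator of $f$, $g$ and $g'$ shows that $[g,g']\in N$. A $3$-cycle supported in a proper clopen subset of $U$ is such a commutator, as it lies in a copy of $\Alt(5)$ inside $G_U$. Every $3$-cycle is a product of two $3$-cycles with proper support, and these are conjugate under $G'$ to $3$-cycles of the previous kind. So $N=G'$.
\end{proof}

\subsection{The full groups}
Let $f$ be a homeomorphism of a clopen set $U\subset C$, and let $C_\alpha\subset U$. The \emph{local action} $f_\alpha$ is defined by $f(\alpha\omega)=\beta f_\alpha(\omega)$, where $\beta$ is the longest common prefix of the paths in $f(C_\alpha)$. The following is the finite presentability of full contracting rational similarity groups, in the case of a strongly connected graph that is not a cycle.

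\begin{thm}[Belk, Bleak, Matucci, Zaremsky \cite{BBMZ}]\label{bbmz}
A group of homeomorphisms of a non-empty clopen set $U\subset C$ is finitely presented if it has the following three properties.
\begin{enumerate}
\item It contains every homeomorphism of $U$ that locally agrees with its elements.
\item For any cones $C_\alpha,C_\beta\subsetneq U$ such that $\alpha,\beta$ end at the same vertex, one of its elements extends $\alpha\omega\mapsto\beta\omega$.
\item There is a finite set of maps which, for each $f$ in the group, contains $f_\alpha$ for all but finitely many $\alpha$.
\end{enumerate}
\end{thm}

\begin{lem}\label{fullfp}
For every non-empty clopen set $U\subset X$, the group $G_U$ is finitely presented.
\end{lem}
\begin{proof}
By Lemma \ref{compress}(\ref{c1}) we can suppose $U\subset C$. The first condition of Theorem \ref{bbmz} is clear, and the second follows from Lemma \ref{compress}(\ref{c2}).

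For the third, choose $t$ such that the restriction of $\xi$ to $B_t$ determines its first edge. Let $T$ be given by Proposition \ref{propX}(\ref{X4}), and choose $k$ such that the first $k$ edges of $\xi$ determine its restriction to $B_T$. Let $f\in G_U$. If $\alpha$ is long enough, then $f$ agrees on $C_\alpha$ with one of finitely many elements $h\in H$. Apply Proposition \ref{propX}(\ref{X4}) with $i=|\alpha|-k$. If $\alpha$ is long enough, all the restrictions on which the conclusion depends are constant on $C_\alpha$. Moreover $\sigma^i(\alpha\omega)$ is the translate of $\omega$ by an element of $B_k$ determined by $\alpha$. Hence
$$f(\alpha\omega)=\beta\,(\omega\cdot g),$$
where the finite path $\beta$ and the element $g\in B_{T+k}$ do not depend on $\omega$. So $f_\alpha$ is determined by $g$ and by the terminal vertex of $\alpha$. This leaves finitely many possibilities, independently of $f$.
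\end{proof}

\subsection{Proof of Proposition \ref{propG}}
In view of Lemma \ref{simple}, it remains to show that $G'$ is finitely presented. Define a simplicial complex as follows. A vertex is an ordered pair of disjoint clopen sets, each of which is the image of $X$ under an $H$-map, and whose union is not $X$. This union is the \emph{support} of the vertex. Vertices span a simplex if their supports are disjoint and do not cover $X$. By Lemma \ref{compress}, every non-empty clopen set properly contains the support of a vertex, and $G'$ acts transitively on the ordered simplices of each dimension.

Any two vertices have neighbours with small disjoint supports, so the complex is connected. Let $(v_i)$ be a closed edge path. Choose pairwise disjoint non-empty clopen sets $O_i$, with $O_i$ disjoint from the supports of $v_i$ and $v_{i+1}$, and vertices $v_i'$ with support properly contained in $O_i$. The triangles $(v_i,v_{i+1},v_i')$ and $(v_i,v_{i-1}',v_i')$ give a homotopy to the closed path $(v_i')$, which lies in a simplex. So the complex is simply connected.

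The stabilizer in $G'$ of an ordered simplex is $G'\cap(G_{U_1}\times\dots\times G_{U_m})$, for a partition of $X$ into $m\ge3$ non-empty clopen sets. Each factor is finitely presented by Lemma \ref{fullfp}, and maps onto $G/G'$ by Lemma \ref{simple}. So the stabilizer projects onto every product of two factors. A subgroup of a product of finitely presented groups with this property is finitely presented \cite[Theorem A]{BHMS}.

Thus $G'$ acts on a simply connected complex with finitely many orbits of simplices in each dimension, and with finitely presented stabilizers. By Brown's criterion \cite{Bro}, it is finitely presented. \qed

\section{The image of $H$}\label{secim}

Let $U_\gamma\subset X$ be the set of points of colour $\gamma$. Since the colouring is proper, the sets $U_\gamma g$, for $g\in B_{5r}$, are disjoint. For $U\subset U_\gamma$ clopen and $P\subset B_{5r}$, let $\Alt(P)_U$ be the group of maps $\xi g\mapsto\xi\pi(g)$ (for $\xi\in U$, $g\in P$), extended by the identity, where $\pi$ ranges over $\Alt(P)$. By Proposition \ref{propX}(\ref{X1}), $E$ contains $\Alt(B)_{U_\gamma}$ for every $\gamma$.

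\begin{lem}\label{two}
If $\gamma,\gamma'$ are colours, $s\in\Sigma$, and $V=U_\gamma\cap U_{\gamma'}s^{-1}$, then $E$ contains $\Alt(B\cup sB)_V$.
\end{lem}
\begin{proof}
Suppose $V\neq\emptyset$, and let $\Lambda$ be generated by $\Alt(B)_{U_\gamma}$ and $\Alt(B)_{U_{\gamma'}}$. For $g\in B_{2r}$, set $V_g=U_\gamma\cap U_{\gamma'}g^{-1}$. By properness, the sets $V_g(B\cup gB)$ are disjoint and $\Lambda$-invariant. Their complement splits into two invariant pieces, on each of which one of the two generating groups acts trivially. On the piece $V_s(B\cup sB)$, the group $\Lambda$ acts as the non-abelian simple group $\Alt(B\cup sB)$.

Let $g\ne s$. There are three-element subsets $P,P'$ of $B$ with $|P\cap sP'|=1$ and $P\cap gP'=\emptyset$. Indeed, put $s$ in $P$ and $1$ in $P'$; each further element has to avoid at most eight values, and $|B|>8$. Consider the commutator of $3$-cycles generating $\Alt(P)_{U_\gamma}$ and $\Alt(P')_{U_{\gamma'}}$. It is nontrivial on the piece of $s$, and trivial on the piece of $g$ and on the two complementary pieces.

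So the kernel of the action of $\Lambda$ on any piece other than that of $s$ maps onto $\Alt(B\cup sB)$. Taking iterated commutators, so does the intersection of these kernels.
\end{proof}

\begin{lem}\label{allU}
The group $E$ contains $\Alt(B)_U$ for every $\gamma$ and every clopen set $U\subset U_\gamma$.
\end{lem}
\begin{proof}
Let $\mathcal B$ be the family of clopen sets $U$ such that $\Alt(B)_{U\cap U_\gamma}\subset E$ for all $\gamma$. It contains each $U_\gamma$ and is closed under complements. It is closed under intersections, because $\Alt(B)$ is perfect.

Let $U\in\mathcal B$, and let $V$ be as in Lemma \ref{two}. Then $V\in\mathcal B$, so $\Alt(B)_{U\cap V}\subset E$. Conjugating by a suitable element of $\Alt(B\cup sB)_V$, we see that $E$ contains $\Alt(sB)_{U\cap V}=\Alt(B)_{(U\cap V)s}$. Letting $\gamma$ and $\gamma'$ vary, we get $Us\in\mathcal B$. So $\mathcal B$ is an $H$-invariant Boolean algebra containing the $U_\gamma$, and it consists of all clopen sets.
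\end{proof}

\begin{proof}[Proof of Proposition \ref{propE}]
Fix $\xi\in X$. Call a triple $(g_1,g_2,g_3)\in H^3$ \emph{admissible} if the points $\xi g_i$ are distinct. Call it \emph{good} if moreover, for all clopen subsets $U$ of some neighbourhood of $\xi$, the $3$-cycle defined by the maps $U\to Ug_i$ belongs to $E$. By compactness, it suffices to show that admissible triples are good. Those in $B^3$ are good by Lemma \ref{allU}.

Suppose that two admissible triples differ in one entry only, say $g_1$ and $g_1g$ with $g\in B$. Choose $g'\in B$ such that $\xi g_1g'$ differs from the four points involved. For a small clopen neighbourhood $O$ of $\xi$, the $3$-cycle on $Og_1,Og_1g,Og_1g'$ belongs to $E$ by Lemma \ref{allU}, and fixes $Og_2$ and $Og_3$ pointwise. Conjugating by it, we see that one triple is good if and only if the other is.

Now start from any admissible triple, and keep two entries fixed. By properness, each ball of radius one in $H$ contains at most two elements which are forbidden for the remaining entry, so it contains an allowed one. Following a geodesic to the identity, we can therefore move this entry into $B$ through allowed values, by steps of length at most $3$. Doing this for the three entries in turn, we reach a good triple.
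\end{proof}

\end{document}
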